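\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\FX}{\mathrm{F}_{r}X}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\Cov}{Cov}

\title{Optimal Topological Overlap in Bounded Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how large the topological overlap constant of a bounded-degree family of complexes can be. For every $d$ and $\eps>0$ we give an explicit infinite family of bounded-degree $d$-dimensional complexes for which every continuous map to $\R^d$ covers some point by at least a $\frac{(d+1)!}{(d+1)^{d+1}}-\eps$ fraction of the $d$-faces. This constant is best possible. The previous lower bound was $\exp(-O(d^7\log d))$.

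Our bound holds for the $d$-skeleton of every sufficiently good local spectral expander of sufficiently high dimension. The proof goes through the faces complex of Dikstein and Dinur, whose vertices are large faces of the original complex. We show that its rational homology vanishes robustly, with constants that do not depend on the size of these faces. Sampling then absorbs every loss in the global part of the argument, and a deformation inside the large faces completes the proof without further loss.
\end{abstract}

\tableofcontents

\section{Introduction}

If an expander graph is drawn on a line, then some point is covered by a constant fraction of its edges. For a good spectral expander this fraction is nearly $1/2$, as it is for the complete graph, so bounded degree costs almost nothing. In this work we show that the same holds in every dimension. The quantity in question was introduced by Gromov \cite{Gro10}.

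\begin{definition}
Let $X$ be a finite simplicial complex with a probability distribution on its set $X(d)$ of $d$-faces. Its \emph{topological overlap constant} in dimension $d$ is
\[
\ov_d(X)=\inf_f\ \max_{y\in\R^d}\ \Pr_{\sigma\in X(d)}[y\in f(\sigma)],
\]
where $f$ ranges over the continuous maps from the $d$-skeleton of $X$ to $\R^d$.
\end{definition}

Throughout the paper $d\ge1$ is fixed, and we write
\[
n=d+1,\qquad \kappa_d=\frac{n!}{n^n}.
\]

\subsection{Overlap in sparse complexes}

Gromov asked for arbitrarily large complexes of bounded vertex degree whose overlap constant is bounded away from zero. For maps that are affine on each face, Fox, Gromov, Lafforgue, Naor and Pach \cite{FGLNP12} answered both this question and its quantitative form: the best constant attainable in bounded degree is the limiting constant of the complete complex.

For continuous maps, existence was proved by Kaufman, Kazhdan and Lubotzky \cite{KKL16} when $d=2$, and by Evra and Kaufman \cite{EK16} for all $d$. The quantitative question remained open. The best bound we know of is $\exp(-O(d^7\log d))$, due to Dikstein and Dinur \cite{DD23a}. The available upper bound is $\kappa_d=e^{-(1+o(1))d}$, and it comes from the point sets of Bukh, Matou\v{s}ek and Nivasch \cite{BMN10}.

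\subsection{Our contribution}

We close this gap. Our main theorem has only a spectral hypothesis.

\begin{theorem}\label{thm:main}
For every $d$ there is $C_d$ such that the following holds for all $\eps\in(0,1)$. If $X$ is an $(\eps^4/C_d)$-one-sided local spectral expander of dimension at least $C_d/\eps^4$, then $\ov_d(X)\ge\kappa_d-\eps$.
\end{theorem}

This applies to the spherical building of $SL_m(\mathbb F_q)$ and to the Ramanujan complexes of \cite{LSV05}, once the rank and the field are large. The $d$-faces in Theorem~\ref{thm:main} are weighted by the top faces that contain them. A suitable choice of $X$ makes these weights uniform, and gives the following.

\begin{theorem}\label{thm:bounded}
Give pure $d$-dimensional complexes the uniform distribution on their $d$-faces.
\begin{enumerate}
\item For every $\eps>0$ there is an explicit infinite family of such complexes, of bounded vertex degree, all satisfying $\ov_d\ge\kappa_d-\eps$.
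\item Every sequence of such complexes with bounded vertex degree and size tending to infinity satisfies $\limsup\ov_d\le\kappa_d$.
\end{enumerate}
\end{theorem}

The new statement is the first item; the second follows from \cite{BMN10,FGLNP12}. For example, the optimal constant is $2/9$ for $d=2$ and $3/32$ for $d=3$.

The plan of the proof comes from the work of Dikstein and Dinur on swap cosystolic expansion \cite{DD23b}. They replace $X$ by its \emph{faces complex} $\FX$. A vertex of $\FX$ is a face of $X$ with $r$ vertices, and disjoint faces span a simplex if their union is a face. Inside a large face one can argue as in the complete complex, up to an error that shrinks with $r$. Coboundary expansion of $\FX$ then joins the local conclusions, provided that it does not deteriorate too quickly with $r$. Their application is agreement testing, which needs $1$-cochains with permutation coefficients. For overlap we need all degrees below $d$, but rational coefficients suffice. We use the following property.

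\begin{definition}[Robust acyclicity]
A weighted $d$-dimensional complex $Y$ is \emph{$(C,\delta_0)$-robustly acyclic} if every $B\subseteq Y(d)$ with $\Pr[B]\le\delta_0$ is contained in a set $A\subseteq Y(d)$ such that $\Pr[A]\le C\Pr[B]$, and $Y(d)\setminus A$ generates a nonempty complex $K$ with $\widetilde H_i(K;\QQ)=0$ for all $i<d$.
\end{definition}

\begin{lemma}\label{lem:robust}
There are $C\ge1$ and $\delta_0,\nu_0\in(0,1)$, depending only on $d$, such that every $d$-dimensional $\nu_0$-two-sided local spectral expander is $(C,\delta_0)$-robustly acyclic.
\end{lemma}

The link graphs of $\FX$ are swap walks, which are excellent expanders. So the lemma applies to $\FX$, and the constants it gives are \emph{independent of $r$}.

Here is how this is used. Suppose that for every $y$, the set $T_y$ of $d$-faces covering $y$ has measure at most $\kappa_d-\eps$. All but an $O_d(1/(\eps^2r))$ fraction of the simplices of $\FX$ see $T_y$ with density below $\kappa_d$. For large $r$, robust acyclicity lets us choose a point of $\FX$ that avoids the exceptional simplices and depends continuously on $y$, in a homological sense. The constants in Lemma~\ref{lem:robust} are poor, but they only affect the choice of $r$.

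It remains to return from $\FX$ to the $d$-skeleton of $X$. A point of $\FX$ defines a probability distribution on the vertices of a face of $X$. Our second tool, Lemma~\ref{lem:descent}, concerns $d$-parameter families of distributions. If $n$ independent samples always have probability less than $\kappa_d$ of forming a forbidden face, then the family can be pushed into the $d$-skeleton so as to avoid the forbidden faces. The resulting family contradicts a form of Brouwer's theorem.

\subsection{Related work}

For affine maps of the complete complex, overlap was proved by Boros and F\"uredi \cite{BF84} in the plane and by B\'ar\'any \cite{Bar82} in general. Gromov \cite{Gro10} obtained the constant $2d/((d+1)(d+1)!)$ for continuous maps. Simpler accounts of his method appear in \cite{Kar12,DKW18}, and small improvements in \cite{MW14,KMS12}. For $d\ge3$ these bounds are below $\kappa_d$, so we cannot use them inside the large faces. Lemma~\ref{lem:descent} takes their place. Accordingly, Theorem~\ref{thm:main} includes the value conjectured for the complete complex in \cite{BMN10}.

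Swap coboundary expansion has been developed further in \cite{DOV26}, with applications to codes and PCPs. Bounded-degree $\mathbb F_2$-coboundary expanders in all dimensions are constructed in \cite{Ope26}. We do not use these results, or the bounds for $1$-cochains in \cite{DD23b}.

Several of our ingredients have a long history. Lemma~\ref{lem:robust} combines Garland's method \cite{Gar73} with a deletion process in the spirit of the heavy and fat faces of \cite{KKL16,EK16}. Building a chain map over a fine triangulation of the target is standard in overlap theorems \cite{Gro10,DKW18}. The potential in Lemma~\ref{lem:descent} is the hypergraph Lagrangian \cite{MS65,FR84}. The principle that a $d$-parameter family can pass critical points of index greater than $d$ comes from min-max theory \cite{LS88}.

\subsection{Open questions}

Our proof needs the dimension of $X$ to grow as $\eps\to0$. Does $\ov_d(X)$ tend to $\kappa_d$ for $\lambda$-two-sided expanders of dimension exactly $d$, as $\lambda\to0$?

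The degrees in Theorem~\ref{thm:bounded} are very large. For graphs, degree $O(\eps^{-2})$ is enough. Is degree polynomial in $1/\eps$ enough for every fixed $d$?

\section{Preliminaries}

\subsection{Local spectral expanders}

All complexes are finite. A \emph{weighted} complex is a pure complex with a distribution of full support on its top faces. A random face of a given size is a uniformly random subset, of that size, of a random top face. The link $X_\tau$ is weighted by conditioning the top face to contain $\tau$. We write $X^{\le k}$ for the $k$-skeleton.

We call $X$ a \emph{$\lambda$-one-sided local spectral expander} if, in every link of dimension at least one, the random walk on the weighted underlying graph has second eigenvalue at most $\lambda$. This includes the link $X_\emptyset=X$. It is \emph{$\lambda$-two-sided} if in addition all eigenvalues of these walks are at least $-\lambda$. Both properties pass to links.

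\begin{claim}\label{claim:skeleton}
If $X$ is a $\lambda$-one-sided local spectral expander of dimension at least $k+1/\lambda$, then $X^{\le k}$ is $\lambda$-two-sided.
\end{claim}
\begin{proof}
In an $m$-dimensional weighted complex, expanding $\E_\sigma(\sum_{v\in\sigma}F(v))^2\ge0$ over top faces shows that all eigenvalues of the underlying graph are at least $-1/m$. Every link graph of $X^{\le k}$ underlies a link of $X$ of dimension at least $1/\lambda$.
\end{proof}

\subsection{Tools from previous works}

An \emph{$(a,b)$-swap pair} $(s,t)$ is obtained by splitting a random face with $a+b$ vertices uniformly into parts of sizes $a$ and $b$.

\begin{theorem}[Swap walks; \cite{DD19}, see also \cite{AJT19}]\label{thm:swap}
Let $(s,t)$ be an $(a,b)$-swap pair in a $\lambda$-two-sided local spectral expander. For all real functions $F,G$,
\[
|\Cov(F(s),G(t))|\le ab\lambda\sqrt{\E F(s)^2\;\E G(t)^2}.
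\]
\end{theorem}

\begin{theorem}[Garland \cite{Gar73}]\label{thm:garland}
If $K$ is a $d$-dimensional $\lambda$-one-sided local spectral expander with $\lambda<1/d$, then $\widetilde H_i(K;\QQ)=0$ for all $i<d$.
\end{theorem}

We use Garland's theorem with arbitrary weights, so we recall its proof in Appendix~\ref{app}.

\subsection{The faces complex}

\begin{definition}[\cite{DD23b}]
Let $X$ be a weighted complex of dimension at least $nr-1$. The vertices of $\FX$ are the faces of $X$ with $r$ vertices. A random $d$-face of $\FX$ is obtained by splitting a random face of $X$ with $nr$ vertices uniformly into $n$ blocks of size $r$. These $d$-faces generate $\FX$.
\end{definition}

In the notation of \cite{DD23b}, this is the $d$-skeleton of $\mathrm F^{r-1}X$.

\begin{claim}\label{claim:faces}
If $X$ is $\lambda$-two-sided, then $\FX$ is $r^2\lambda$-two-sided.
\end{claim}
\begin{proof}
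For $j\le d-1$, a random edge in the link of $\{A_1,\dots,A_j\}$ is an $(r,r)$-swap pair in $X_{A_1\cup\dots\cup A_j}$. Apply Theorem~\ref{thm:swap} there.
\end{proof}

\subsection{Points as distributions}

Let $\Delta_V\subseteq\R^V$ be the simplex of probability distributions on a finite set $V$. We realize a complex $X$ on $V$ as $|X|=\{x\in\Delta_V:\supp x\in X\}$, and $f(\tau)$ always denotes the image of the closed face $\tau$. Let
\[
u:|\FX|\to|X|
\]
send each block to the uniform distribution on it, and be linear on each simplex.

The \emph{Lagrangian} of $T\subseteq\binom Vn$ is the polynomial
\[
L_T(x)=\sum_{\sigma\in T}\prod_{v\in\sigma}x_v .
\]
For $x\in\Delta_V$, the probability that $n$ independent samples from $x$ form a member of $T$ is $n!\,L_T(x)$. In particular, $L_T(x)=0$ if and only if $\supp x$ contains no member of $T$.

\section{Robust acyclicity}

In this section we prove Lemma~\ref{lem:robust}. Starting from $B$, we repeatedly delete a face that has lost a noticeable part of its star. When this stops, every surviving link is still an expander, and Garland's theorem applies. The issue is to bound the cascade of deletions. A deletion is caused either by larger faces, or by faces that are incomparable with the deleted one. Swap walks show that the second cause contributes little.

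\begin{proof}[Proof of Lemma~\ref{lem:robust}]
Set $\theta_d=1/(4d)$, and $\theta_{k-1}=\theta_k/2^{n+1}$ for $1\le k\le d$. Set
\[
C'=(1+1/\theta_0)^d,\qquad C=2^{n+1}C',\qquad \delta_0=\theta_0/C,\qquad \nu_0=1/(2n^2C').
\]
Let $Y$ be a $d$-dimensional $\nu_0$-two-sided expander, and let $\Pr[B]\le\delta_0$.

\paragraph{The deletion process.}
Begin with $A=B$. Call a face $\tau$ with $|\tau|\le d$ \emph{alive} if it lies in a $d$-face outside $A$, and \emph{heavy} if $\Pr[\sigma\in A\mid\sigma\supseteq\tau]>\theta_{|\tau|}$. While an alive heavy face exists, choose one, $\tau$, of smallest size. If $\tau=\emptyset$, halt. Otherwise \emph{delete} $\tau$, by adding to $A$ all $d$-faces that contain it. Subsets of an alive face are alive, so
\begin{equation}\label{eq:light}
\text{just before $\tau$ is deleted, no proper subset of $\tau$ is heavy.}
\end{equation}
For $1\le k\le d$ let $G_k$ be the set of all deleted faces of size $k$. Put $G_n=B$, and regard its members as deleted before the process began. Let $g_k=\Pr[G_k]$ and $g=g_1+\dots+g_n$.

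\paragraph{Few faces are deleted.}
Let $(z_1,\dots,z_n)$ be a random $d$-face in uniformly random order, and write $z_J=\{z_j:j\in J\}$. Fix $1\le k\le d$ and let $I=\{1,\dots,k\}$. When $\tau\in G_k$ was deleted, more than a $\theta_k$ fraction of the $d$-faces containing it contained a face deleted earlier. That earlier face is not a subset of $\tau$, since $\tau$ was alive. Hence
\begin{equation}\label{eq:charge}
\theta_kg_k\le\sum_{J\not\subseteq I}\Pr\big[z_I\in G_k,\text{ and $z_J$ was deleted before $z_I$}\big].
\end{equation}
A term with $J\supsetneq I$ is at most $g_{|J|}$, and there $|J|>k$.

In the other terms $I$ and $J$ are incomparable. Condition on $z_{I\cap J}=\rho$. Let $E_\rho$ consist of the members of $G_1\cup\dots\cup G_d$ that strictly contain $\rho$, except for the last of them to be deleted. The event in \eqref{eq:charge} implies $z_J\in E_\rho$. Just before that last deletion, $A$ contained every $d$-face containing a member of $E_\rho$. So \eqref{eq:light} gives
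\[
\Pr[z_J\in E_\rho\mid\rho]\le\theta_{|\rho|}\le\theta_{k-1}.
\]
Given $\rho$, the pair $(z_{I\setminus J},z_{J\setminus I})$ is a swap pair in $Y_\rho$. Write $a_\rho=\Pr[z_I\in G_k\mid\rho]$ and $b_\rho=\Pr[z_J\in G_{|J|}\mid\rho]$. By Theorem~\ref{thm:swap},
\[
\Pr[z_I\in G_k,\ z_J\in E_\rho\mid\rho]\le\theta_{k-1}a_\rho+n^2\nu_0\sqrt{a_\rho b_\rho}.
\]
Averaging over $\rho$ bounds the term by $\theta_{k-1}g_k+n^2\nu_0g$. Thus
\[
\theta_kg_k\le2^n\Big(\theta_{k-1}g_k+n^2\nu_0g+\sum_{j>k}g_j\Big).
\]
Put $S_k=n^2\nu_0g+\sum_{j\ge k}g_j$. Since $\theta_k=2^{n+1}\theta_{k-1}$, we get $g_k\le S_{k+1}/\theta_0$, that is, $S_k\le(1+1/\theta_0)S_{k+1}$. Therefore
\[
g\le S_1\le C'S_n=g/2+C'\Pr[B].
\]
The final set $A$ satisfies $\Pr[A]\le2^ng\le C\Pr[B]\le\theta_0$. In particular $\emptyset$ is alive and not heavy. So the process ended because no alive face was heavy.

\paragraph{The surviving complex expands.}
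Let $K$ be generated by $Y(d)\setminus A$, with the conditional distribution. Fix $\tau\in K$ with $|\tau|\le d-1$. Let $w$ be the distribution on ordered edges of $Y_\tau$, and let $m$ be its marginal. The edge weights of $K_\tau$ are proportional to
\[
w'(a,b)=w(a,b)\Pr\big[\sigma\notin A\mid\sigma\supseteq\tau\cup\{a,b\}\big].
\]
For a vertex $a$ of $K_\tau$, the face $\tau\cup\{a\}$ is alive and hence not heavy. So $m'(a):=\sum_bw'(a,b)\ge(1-\theta_d)m(a)$. If $F$ is supported on the vertices of $K_\tau$ and $\sum_am(a)F(a)=0$, then
\begin{align*}
\sum_{a,b}w'(a,b)F(a)F(b)
&\le\sum_{a,b}w(a,b)F(a)F(b)+\sum_a(m(a)-m'(a))F(a)^2\\
&\le(\nu_0+\theta_d)\sum_am(a)F(a)^2
\le\frac{\nu_0+\theta_d}{1-\theta_d}\sum_am'(a)F(a)^2 .
\end{align*}
These functions form a subspace of codimension one. By the Courant--Fischer theorem, and since $\nu_0\le\theta_d$, the second eigenvalue of $K_\tau$ is at most $2/(3d)$. Theorem~\ref{thm:garland} completes the proof.
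\end{proof}

\section{Avoiding sparse sets of faces}

Let $Q\subseteq\R^d$ be a $d$-dimensional cube. We would like a continuous map $Q\to|Y|$ that avoids a sparse set of faces, where this set varies over $Q$. Rational acyclicity does not give such a map. It does give a multivalued one, parametrized by a polyhedron $P$ over $Q$, and Brouwer's theorem remains true for it.

\begin{lemma}\label{lem:select}
For all $C\ge1$ and $\delta_0>0$ there is $\delta=\delta(d,C,\delta_0)>0$ with the following property. Let $Y$ be $(C,\delta_0)$-robustly acyclic. Let $\{O_i\}$ be an open cover of $Q$, and let $B_i\subseteq Y(d)$ satisfy $\Pr[B_i]\le\delta$. Then there are a compact polyhedron $P$ of dimension at most $d$ and continuous maps $\pi:P\to Q$ and $\gamma:P\to|Y|$ such that:
\begin{enumerate}
\item For every $p\in P$ there is $i$ such that $\pi(p)\in O_i$ and $\gamma(p)$ lies in a closed $d$-face that does not belong to $B_i$.
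\item For every continuous $F:P\to\operatorname{int}Q$ there is $p\in P$ with $F(p)=\pi(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut $Q$ into small equal cubes, and cut each of them into $d!$ simplices in the standard way. For a fine enough grid, each $d$-simplex $s$ lies in some $O_{i(s)}$. Each simplex is contained in at most $M=M(d)$ others, however fine the grid is. Put $\delta=\delta_0/(CM)^d$.

Define $A(s)\subseteq Y(d)$ by downward induction on $\dim s$. For a $d$-simplex, apply robust acyclicity to $B_{i(s)}$. For any other simplex, apply it to $\bigcup_{s'\supsetneq s}A(s')$. In codimension $j$ the set to which we apply it has measure at most $(CM)^j\delta\le\delta_0$, as required. Let $K(s)$ be the complex generated by $Y(d)\setminus A(s)$. Then $K(s)\subseteq K(s')$ whenever $s\subseteq s'$.

Let $P$ be the $d$-skeleton of the subcomplex $\bigcup_s s\times|K(s)|$ of the product cell complex $Q\times|Y|$. Let $\pi$ and $\gamma$ be the two projections. Every point of $P$ lies in $s\times|K(s)|$ for some $d$-simplex $s$, which gives the first item.

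We next define a chain map $\Phi$ from the rational simplicial chains of $Q$ to the rational cellular chains of $P$, with $\Phi(s)$ supported in $s\times|K(s)|$. Send a vertex $s$ to any vertex of $s\times|K(s)|$. For a simplex of dimension $1\le k\le d$, the chain $\Phi(\partial s)$ is a reduced $(k-1)$-cycle in $s\times|K(s)|$. It bounds there, and we let $\Phi(s)$ be a filling. By induction $\pi_\#\Phi(s)=s$, since $\pi_\#\Phi(s)$ is a multiple of $s$ with boundary $\partial s$. Put $P_0=\pi^{-1}(\partial Q)$. Applying $\Phi$ to the fundamental chain of $Q$ shows that
\[
\pi_*:H_d(P,P_0;\QQ)\to H_d(Q,\partial Q;\QQ)\quad\text{is nonzero.}
\]

Suppose that $F(p)\ne\pi(p)$ for all $p$. Let $\pi'(p)$ be the point where the ray from $F(p)$ through $\pi(p)$ meets $\partial Q$. Then $\pi'$ is continuous and equals $\pi$ on $P_0$. The straight-line homotopy gives $\pi_*=\pi'_*=0$, a contradiction.
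\end{proof}

\section{Descent to the $d$-skeleton}

In this section we prove the lemma that takes us from large faces back to $d$-faces. This is where the constant $\kappa_d$ enters.

\begin{lemma}[Descent]\label{lem:descent}
Let $P$ be a compact polyhedron of dimension at most $d$. Let $T_p\subseteq\binom Vn$, for $p\in P$, be such that $\{p:\sigma\in T_p\}$ is closed for every $\sigma$. Let $g:P\to\Delta_V$ be continuous, with $L_{T_p}(g(p))<n^{-n}$ for all $p$. Then there is a continuous $h:P\to\Delta_V$ such that for all $p$,
\[
\supp h(p)\subseteq\supp g(p),\qquad|\supp h(p)|\le n,\qquad\supp h(p)\notin T_p .
\]
\end{lemma}

The condition on supports is what makes the lemma usable in a sparse complex: if $g$ takes values in $|X|$, then so does $h$. We first find directions in which the Lagrangian decreases. We then treat a fixed family $T$, and finally let $T$ vary with $p$.

\subsection{Directions of descent}

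For $z\in\Delta_V$ let $W_z=\{w\in\R^V:\supp w\subseteq\supp z,\ \sum_vw_v=0\}$.

\begin{claim}\label{claim:index}
Let $\eta>0$ and $H(x)=\log L_T(x)-\eta\|x\|_2^2$. Let $z\in\Delta_V$ satisfy $0<L_T(z)<n^{-n}$. Then either $H$ has a negative derivative at $z$ in some direction of $W_z$, or the Hessian of $H$ at $z$ is negative definite on an $n$-dimensional subspace of $W_z$.
\end{claim}

\begin{proof}
Let $\tau=\supp z$ and $k=|\tau|$. As $L_T(z)>0$, we have $k\ge n$.

If $k=n$, then $L_T$ restricted to the face $\tau$ is the product of the coordinates. On the interior of this face $H$ is strictly concave and symmetric, so its only critical point is the barycenter. There $L_T=n^{-n}$, so $z$ is not critical.

Now let $k>n$. Draw $\sigma\in T$ with probability $\prod_{v\in\sigma}z_v/L_T(z)$. Let $q_v=\Pr[v\in\sigma]$, let $D=\operatorname{diag}(q_v)_{v\in\tau}$, and let $\Sigma$ be the covariance matrix of the indicator vector of $\sigma$. Since $L_T$ is multilinear,
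\[
\big(z_az_b\,\partial_a\partial_b\log L_T(z)\big)_{a,b\in\tau}=\Sigma-D .
\]
Rows and columns with $q_v=0$ vanish. On the remaining coordinates, $D^{-1/2}\Sigma D^{-1/2}$ is positive semidefinite, and its trace is
\[
\sum_{v:\,q_v>0}(1-q_v)\le k-n,
\]
because $\sum_vq_v=n$. As $k-n\ge1$, at most $k-n-1$ of its eigenvalues exceed $1$. So $\Sigma-D$ has at most $k-n-1$ positive eigenvalues. The Hessian of $\log L_T$ is therefore negative semidefinite on a subspace of $\R^\tau$ of dimension $n+1$. This subspace meets $W_z$ in dimension at least $n$, and the term $-\eta\|x\|_2^2$ makes the Hessian negative definite there.
\end{proof}

\subsection{A fixed family of faces}

\begin{proposition}\label{prop:fixed}
Let $P$ be a compact polyhedron of dimension at most $d$, and let $\varphi:P\to\Delta_V$ be continuous with $L_T\circ\varphi<n^{-n}$. There is a homotopy $(\varphi_t)_{t\in[0,1]}$ starting at $\varphi$ such that $\supp\varphi_t(p)\subseteq\supp\varphi(p)$ and $L_T(\varphi_t(p))<n^{-n}$ for all $t,p$, and $L_T\circ\varphi_1=0$.
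\end{proposition}

\begin{proof}
Choose $b,\eta>0$ with $\max L_T\circ\varphi<b$ and $be^\eta<n^{-n}$. Put $\Psi(x)=L_T(x)e^{-\eta\|x\|_2^2}$, so that $H=\log\Psi$. On $\Delta_V$, the inequality $\Psi\le b$ implies $L_T<n^{-n}$. Call a map \emph{reachable} if it is homotopic to $\varphi$ within $\{\Psi<b\}$ by a homotopy that preserves supports. Let $m$ be the infimum of $\max\Psi\circ\psi$ over reachable maps $\psi$. We show that $m=0$.

Suppose that $m>0$, and let $Z=\{x\in\Delta_V:m/2\le\Psi(x)\le b\}$. By Claim~\ref{claim:index} and compactness, there are points $z_1,\dots,z_M\in Z$, radii $\rho_j>0$ and $c>0$ as follows. The Euclidean balls $B(z_j,\rho_j)$ cover $Z$. On $B(z_j,4\rho_j)$, both $L_T$ and the coordinates in $\supp z_j$ are positive. Moreover, one of these holds throughout $B(z_j,4\rho_j)$:
\begin{itemize}
\item[(a)] $\partial_{w_j}H\le-c$, for a fixed unit vector $w_j\in W_{z_j}$;
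\item[(b)] $\partial_w^2H\le-2c$, for all unit vectors $w$ in a fixed $n$-dimensional subspace $E_j\subseteq W_{z_j}$.
\end{itemize}
Let $s_0=\min(1,\min_j\rho_j/M)$. Let $\beta_j:\R^V\to[0,1]$ be continuous, equal to $1$ on $B(z_j,2\rho_j)$, and zero outside $B(z_j,3\rho_j)$.

Given a map $\psi:P\to\Delta_V$ and $\xi>0$, we define the \emph{$j$-th move}. In case (a) put $w(p)=w_j$. In case (b), on the closed set where $\|\psi(p)-z_j\|\le3\rho_j$, let $G(p)$ be the orthogonal projection of $\nabla H(\psi(p))$ to $E_j$. Extend $G$ continuously to $P$. Since $\dim P<n=\dim E_j$, there is a nowhere vanishing $G':P\to E_j$ within $\xi$ of $G$: take a piecewise linear approximation and translate it slightly. Put $w=-G'/\|G'\|$, so that $\langle G,w\rangle\le\xi$. In both cases, Taylor's theorem gives
\begin{equation}\label{eq:step}
H(\psi(p)+sw(p))\le H(\psi(p))+\xi-cs^2
\end{equation}
whenever $0\le s\le s_0$ and $\psi(p)\in B(z_j,3\rho_j)$. The move is the homotopy $\psi+t\,s_0\,(\beta_j\circ\psi)\,w$, for $t\in[0,1]$. It stays in $\Delta_V$ and preserves supports.

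Start from a reachable $\psi$ with $\max\Psi\circ\psi<me^{cs_0^2}$, and perform moves $1,\dots,M$ in turn, each on the current map. By \eqref{eq:step}, no value of $\Psi$ ever exceeds $e^{M\xi}$ times its initial value. Each point travels a distance of at most $\min_j\rho_j$. So a point that starts in $B(z_j,\rho_j)$ is in $B(z_j,2\rho_j)$ when move $j$ begins, and takes a step of length $s_0$. Thus at points that start in $Z$, the value of $\Psi$ is multiplied in total by at most $e^{M\xi-cs_0^2}$. All other points start with $\Psi<m/2$. For small $\xi$, the final map is therefore reachable and has $\Psi<m$ everywhere. This contradicts the definition of $m$.

So $m=0$. Put $t_0=1/(2n|V|)$, and take a reachable $\psi$ with $L_T\circ\psi<t_0^n$. We finish with the homotopy $R_t\circ\psi$, for $0\le t\le t_0$, where
\[
R_t(x)_v=\frac{(x_v-t)_+}{\sum_a(x_a-t)_+}.
\]
Supports only shrink. The denominator is at least $1/2$, so $L_T$ stays below $(2t_0)^n\le n^{-n}$. Every $\sigma\in T$ has a vertex $v$ with $\psi(p)_v<t_0$, so $L_T(R_{t_0}\psi(p))=0$.
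\end{proof}

\subsection{A varying family of faces}

\begin{proof}[Proof of Lemma~\ref{lem:descent}]
We go through all families $T\subseteq\binom Vn$ in order of nonincreasing size, and modify $g$ without enlarging supports. We keep the inequality $L_{T_p}(g(p))<n^{-n}$ for all $p$. We also keep an open set $O$ on which $L_{T_p}(g(p))=0$, and which contains every $p$ whose family $T_p$ has been treated. Initially $O=\emptyset$.

Let $T$ be the next family. The set $Z=\{p\notin O:T_p\supseteq T\}$ is compact. Larger families have been treated, so $T_p=T$ on $Z$. Hence $Z$ lies in the open set
\[
U=\{p:T_p\subseteq T\text{ and }L_T(g(p))<n^{-n}\}.
\]
Choose a compact subpolyhedron $P'\subseteq U$ that is a neighborhood of $Z$. Choose a continuous $t:P\to[0,1]$ that vanishes outside the interior of $P'$ and equals $1$ on an open set $O'\supseteq Z$. Apply Proposition~\ref{prop:fixed} to $T$ and $g|_{P'}$, and replace $g(p)$ by $\varphi_{t(p)}(p)$ on $P'$.

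The new map is continuous. On $P'$ we have $L_{T_p}(g(p))\le L_T(g(p))<n^{-n}$, and on $O'$ this value is zero. It remains zero on $O$, because supports have not grown. So we may replace $O$ by $O\cup O'$ and continue.

At the end, $\supp g(p)$ contains no member of $T_p$, for any $p$. Let $h$ be a simplicial approximation of $g$ on a fine triangulation of $P$. Then $\supp h(p)\subseteq\supp g(p)$, and $|\supp h(p)|\le n$ since $\dim P\le d$.
\end{proof}

\section{Topological overlap of local spectral expanders}

We now combine the tools. We need two more claims. The first says that a typical simplex of the faces complex samples a given set of $d$-faces well, at all of its points simultaneously. The second handles faces of dimension below $d$.

\subsection{Sampling and general position}

\begin{claim}\label{claim:sample}
Let $r\ge n$, let $X$ be a $\lambda$-two-sided local spectral expander of dimension at least $nr-1$, and let $T\subseteq X(d)$. The probability that a random $d$-face of $\FX$ contains a point $x$ with $n!\,L_T(u(x))\ge\Pr[T]+\eps$ is at most $n^{n+2}(1/r+\lambda)/\eps^2$.
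\end{claim}

\begin{proof}
Let $(z_1,\dots,z_{nr})$ be a random face of $X$ in uniformly random order. Split the positions into $n$ intervals $I_1,\dots,I_n$ of length $r$. The corresponding blocks form a random $d$-face of $\FX$. For a pattern $j\in[n]^n$, consider the tuples $(i_1,\dots,i_n)$ of distinct positions with $i_a\in I_{j_a}$. Let $Z_j$ be the fraction of these tuples for which $\{z_{i_1},\dots,z_{i_n}\}\in T$.

We have $\E Z_j=\Pr[T]$. Two independent uniform tuples share a position with probability at most $n^2/r$. Two disjoint tuples give an $(n,n)$-swap pair. So by Theorem~\ref{thm:swap}, $\operatorname{Var}Z_j\le n^2(1/r+\lambda)$. By Chebyshev's inequality and a union bound, all $Z_j$ are below $\Pr[T]+\eps$, except with the stated probability.

Finally, let $x$ lie in the chosen face. A sample from $u(x)$ is a uniform vertex of a random block. Given the pattern $j$ of blocks used by $n$ samples, they form a member of $T$ with probability at most $Z_j$. Hence $n!\,L_T(u(x))\le\max_jZ_j$.
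\end{proof}

\begin{claim}\label{claim:generic}
Every continuous map $|X^{\le d}|\to\R^d$ is a uniform limit of continuous maps $f$ with the following property. For each $y\in\R^d$ there is a set $S_y$ of at most $d^2$ vertices that meets every face $\tau$ with $|\tau|\le d$ and $y\in f(\tau)$.
\end{claim}

This is a routine general position argument, and we give it in Appendix~\ref{app}.

\subsection{Proof of Theorem~\ref{thm:main}}

\paragraph{Parameters.}
Take $C,\delta_0,\nu_0$ from Lemma~\ref{lem:robust} and $\delta$ from Lemma~\ref{lem:select}. Decrease $\delta$ so that $\delta\le\nu_0$. It depends only on $d$. Put
\[
r=\left\lceil\frac{4n^{n+2}}{\delta\eps^2}\right\rceil,\qquad\lambda=\frac{\delta}{2n^3r^2}.
\]
For large $C_d$, the hypothesis makes $X$ a $\lambda$-one-sided expander of dimension at least $nr+1/\lambda$. Replace $X$ by its $(nr-1)$-skeleton, which does not change $\ov_d$. By Claim~\ref{claim:skeleton}, $X$ is now $\lambda$-two-sided. By Claim~\ref{claim:faces} and Lemma~\ref{lem:robust}, $\FX$ is $(C,\delta_0)$-robustly acyclic. Also, every vertex of $X$ has probability at most $\lambda$, by Theorem~\ref{thm:swap} with $a=b=1$ and $F=G$ the indicator of that vertex.

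\paragraph{The exceptional faces.}
For a continuous map $f:|X^{\le d}|\to\R^d$, write $T_y=\{\sigma\in X(d):y\in f(\sigma)\}$. Suppose that $\Pr[T_y]\le\kappa_d-\eps$ for all $y$. If the images of a family of faces have no common point, this stays true after a small perturbation of $f$. There are finitely many families, so we may assume that $f$ is as in Claim~\ref{claim:generic}.

Let $Q$ be a cube whose interior contains the image of $f$. For $y\in Q$, obtain $O_y$ from $Q$ by removing the images of all faces of $X^{\le d}$ that do not cover $y$. This is an open neighborhood of $y$ in $Q$, and every face that covers a point of $O_y$ also covers $y$.

Let $B_y$ consist of the $d$-faces of $\FX$ that have a block meeting $S_y$, or contain a point $x$ with $L_{T_y}(u(x))\ge n^{-n}$. By Claim~\ref{claim:sample},
\[
\Pr[B_y]\le nr\,d^2\lambda+\frac{n^{n+2}}{\eps^2}\Big(\frac1r+\lambda\Big)\le\frac\delta2+\frac\delta2=\delta .
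\]

\paragraph{From the faces complex to $X$.}
Apply Lemma~\ref{lem:select} to $\FX$, the cover $\{O_y\}$ and the sets $B_y$. We get $P,\pi,\gamma$, and we put $g=u\circ\gamma:P\to|X|$. For each $p$ there is $y(p)\in Q$ such that
\begin{equation}\label{eq:good}
\pi(p)\in O_{y(p)},\qquad\supp g(p)\cap S_{y(p)}=\emptyset,\qquad L_{T_{y(p)}}(g(p))<n^{-n}.
\end{equation}
Since $T_{\pi(p)}\subseteq T_{y(p)}$, Lemma~\ref{lem:descent} applies to $g$ and the families $T_{\pi(p)}$. It gives a continuous $h:P\to|X^{\le d}|$ with $\supp h(p)\subseteq\supp g(p)$ and $\supp h(p)\notin T_{\pi(p)}$.

By the second item of Lemma~\ref{lem:select}, there is $p$ with $f(h(p))=\pi(p)$. The face $\tau=\supp h(p)$ then covers $\pi(p)$. If $|\tau|=n$, then $\tau\in T_{\pi(p)}$, which was excluded. If $|\tau|\le d$, then $\tau$ covers $y(p)$ and so meets $S_{y(p)}$, contrary to \eqref{eq:good}. This contradiction proves the theorem. \qed

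\subsection{Proof of Theorem~\ref{thm:bounded}}

For every $D\ge2$ and $\lambda>0$, Kaufman and Oppenheim \cite{KO18} construct an explicit infinite family of bounded-degree, $(D+1)$-partite, $D$-dimensional $\lambda$-one-sided local spectral expanders, with uniform weights on the top faces. They are coset complexes, so a group of color-preserving automorphisms acts transitively on their top faces. The symmetrization of Friedgut and Iluz turns them into regular complexes.

\begin{claim}[After \cite{FI20}]\label{claim:regular}
For every $D\ge2$ and $\lambda>0$ there is an explicit infinite family of bounded-degree $D$-dimensional $\lambda$-one-sided local spectral expanders in which the distribution on faces of each dimension is uniform.
\end{claim}

\begin{claim}[After \cite{BMN10,FGLNP12}]\label{claim:upper}
For every $\eps>0$ there is $\mu>0$ such that $\ov_d(X)\le\kappa_d+\eps$ whenever every vertex of $X$ has probability at most $\mu$.
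\end{claim}

Both claims are proved in Appendix~\ref{app}. For the first item of the theorem, take the $d$-skeletons of the complexes in Claim~\ref{claim:regular}, with $D$ and $\lambda$ as required by Theorem~\ref{thm:main}. For the second item, the largest vertex probability tends to zero along any such sequence, so Claim~\ref{claim:upper} applies. \qed

\appendix
\section{Deferred proofs}\label{app}

\begin{proof}[Proof of Theorem~\ref{thm:garland}]
It suffices to show that reduced real cohomology vanishes in degrees $0\le i<d$. Let $\phi$ be an $i$-cocycle orthogonal to all coboundaries, in the weighted inner product. For an ordered face $\tau$ with $i$ vertices, orthogonality says that $\phi_\tau(v)=\phi(\tau,v)$ has mean zero on $K_\tau$. Expand the square of the coboundary of $\phi$ on a random ordered $(i+1)$-face $(\tau,a,b)$. By antisymmetry,
\[
0=(i+2)\,\E\phi^2-(i+2)(i+1)\,\E[\phi_\tau(a)\phi_\tau(b)]\ge(i+2)\big(1-(i+1)\lambda\big)\,\E\phi^2 .
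\]
Since $(i+1)\lambda<1$, we get $\phi=0$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:generic}]
By the Stone--Weierstrass theorem we may start from a polynomial map $f$. For $w\in(\R^d)^V$ put $f_w(x)=f(x)+\sum_vx_vw_v$. Fix pairwise disjoint faces $\tau_1,\dots,\tau_n$ of dimension below $d$, and vertices $v_j\in\tau_j$. Fix the differences $w_v-w_{v_j}$ for $v\in\tau_j$, and the vectors $w_v$ for all $v$ outside these faces. Then $f_w=F_j+w_{v_j}$ on $\tau_j$, where $F_j$ is a fixed polynomial map.

If the $n$ images share a point $y$, then $(w_{v_j})_j=(y-F_j(x_j))_j$ for some $x_j\in\tau_j$. Such vectors form a null set in $\R^{nd}$, since they are a polynomial image of a set of dimension at most $d+n(d-1)=nd-1$. By Fubini's theorem, for almost every $w$ no point is covered by $n$ disjoint faces of dimension below $d$. Take a small such $w$. Let $S_y$ be the union of a maximal disjoint family of faces of dimension below $d$ that cover $y$. This family has at most $d$ members, each with at most $d$ vertices.
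\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:regular}]
Let $X$ be a Kaufman--Oppenheim complex with parameter $\lambda/D$. For each permutation $\alpha$ of the colors, let $X^\alpha$ be $X$ recolored by $\alpha$. Let $X'$ be the partite product of all the $X^\alpha$. A vertex of color $i$ in $X'$ is a tuple of vertices of color $i$, one from each factor. A top face is a tuple of top faces, matched by color. The degrees of $X'$ are bounded in terms of $D$ and the degrees of $X$.

In $X$, the number $m(c)$ of top faces containing a face depends only on its color set $c$. In $X'$ this number is $\prod_\alpha m(\alpha^{-1}c)$, which depends only on $|c|$. So all face distributions of $X'$ are uniform.

Consider a link with $k\ge2$ colors in a partite complex. Let $\lambda_{ij}$ be the norm of the walk from color $i$ to color $j$, on functions of mean zero. Functions constant on each color give the eigenvalues $1$ and $-1/(k-1)$. On their orthogonal complement, the largest eigenvalue lies between $\max\lambda_{ij}/(k-1)$ and $\max\lambda_{ij}$. The lower bound comes from test functions supported on two colors, and the upper bound from Cauchy--Schwarz. Hence $\lambda_{ij}\le\lambda$ in all links of $X$. In a link of $X'$, the walk between two colors is a tensor product of such walks, so again $\lambda_{ij}\le\lambda$. Thus $X'$ is $\lambda$-one-sided.
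\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:upper}]
By \cite[Theorem 1.3]{BMN10}, for every $m$ there is an $m$-point set $S\subseteq\R^d$ such that no point lies in more than $(m/n)^n+O(m^d)$ of the $d$-simplices spanned by $S$. Fix $m$ so large that each $y$ lies in the convex hull of $n$ independent uniform points of $S$ with probability at most $\kappa_d+\eps/2$.

Map the vertices of $X$ to independent uniform points of $S$, and extend affinely. For a fixed $y$, the measure of the $d$-faces covering $y$ has mean at most $\kappa_d+\eps/2$. Its variance is at most the probability that two independent $d$-faces meet, which is at most $n^2\mu$. This random variable depends on $y$ only through the set of tuples in $S^n$ whose convex hull contains $y$, and there are at most $2^{m^n}$ such sets. For small $\mu$, Chebyshev's inequality and a union bound give a map in which every point is covered by measure at most $\kappa_d+\eps$.
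\end{proof}

\end{document}
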